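\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Nres}{Nres}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\wt}{wt}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
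\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Connectedness principle and $\Gm$-actions]{Connectedness principle and $\Gm$-actions in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a pair, projective over an excellent scheme $S$, with $-(K_X+B)$ nef over $S$.
Suppose that the non-klt locus meets a connected fiber in a disconnected set.
We prove that, \'etale locally on $S$, the multiplicative group acts on $(X,B)$ itself, and that the non-klt locus consists of the source and the sink of the action.
It follows that $(X,B)$ is crepant birational to a standard $\pp^1$-link.
There is no condition on the characteristic or on the residue fields.
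The result is unconditional up to dimension four, and it holds in every dimension for pairs that locally have log resolutions.
The proof does not use the minimal model program.
\end{abstract}

\maketitle

\section{Introduction}

The non-klt locus $\Nklt(X,B)$ of a pair is defined by a local condition on singularities.
Its global shape, however, is constrained by the sign of $K_X+B$.
In characteristic zero, Shokurov and Koll\'ar showed that it is connected when $-(K_X+B)$ is nef and big \cite[5.7]{Sho}, \cite[Theorem 17.4]{Kol92}.
The pair $(\pp^1,\{0\}+\{\infty\})$ shows that bigness is needed.
The following conjecture of Hacon and Han \cite{HH} says that no further components can appear.

\begin{conjecture}\label{conj}
If $f\colon X\to S$ is a contraction and $-(K_X+B)$ is nef over $S$, then no fiber of $\Nklt(X,B)\to S$ has more than two connected components.
\end{conjecture}

For varieties in characteristic zero, this was proved by Birkar \cite{Bir} and by Filipazzi and Svaldi \cite{FS}; see \cite{Das} for analytic spaces.
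Extending \cite[Proposition 4.37]{Kol13}, they also show that in the disconnected case a birational model of $X$ is fibered in copies of the above example.

In positive characteristic, Nakamura and Tanaka treated the nef and big case for threefolds over perfect fields with $p>5$ \cite{NT}.
The closest result to ours is due to Filipazzi and Waldron \cite[Theorem 1.2]{FW}.
They prove Conjecture \ref{conj} for $\dim X\le 3$, rational coefficients and residue characteristics $p>5$, unless $f(X)$ is a closed point with imperfect residue field.
In the disconnected case they produce a birational model that is a weak $\pp^1$-link, and a standard one over a perfect field.

In this work we remove these restrictions, and we replace the birational description of the disconnected case with a biregular one.
Let $\Nres(X,B)$ be the closed set of points of $X$ having no neighborhood over which $(X,B)$ has a log resolution.
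It is conjecturally empty.
It contains no point of codimension at most three \cite{CP,CJS}, and no point of residue characteristic zero \cite{Tem}.

\begin{theorem}\label{thm:main}
Let $S$ be an excellent scheme with a dualizing complex.
Let $(X,B)$ be a pair with real coefficients, and let $f\colon X\to S$ be a projective morphism with $-(K_X+B)$ nef over $S$.
Let $s\in S$ be a point with connected fiber $X_s$.
Assume that $X_s\cap\Nres(X,B)$ is finite; this holds if $\dim X\le 4$, if $\operatorname{char}k(s)=0$, or if $(X,B)$ has a log resolution.

Suppose that $X_s\cap\Nklt(X,B)$ is disconnected.
Then, after an \'etale base change $(s'\in S')\to(s\in S)$ with $k(s')=k(s)$, we have the following.
\begin{enumerate}
\item The pair $(X,B)$ is log canonical and has exactly two non-klt places.
Their centers $Z_0$ and $Z_1$ are disjoint and normal, and they dominate $f(X)$.
The connected components of $X_s\cap\Nklt(X,B)$ are $X_s\cap Z_0$ and $X_s\cap Z_1$.
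\item The group $\Gm$ acts faithfully on $X$ over $S$, preserving every component of $B$.
The source and the sink of the action are $Z_0$ and $Z_1$.
\item The pair $(X,B)$ is crepant birational over $S$ to a standard $\pp^1$-link $(Y,D_0+D_1+\Delta)\to T$, with $T$ projective over $S$.
The birational map identifies $Y\setminus(D_0\cup D_1)$ with an open subset of $X$.
\end{enumerate}
\end{theorem}

Here the source and the sink are the closures of the two limit points of the generic orbit.
We do not know a reference for (2) even over $\mathbb{C}$.
It is a converse to the familiar fact that the source and the sink of an action preserving $B$ are non-klt centers, which is used for instance in \cite{Mor}.

Theorem \ref{thm:main} is a special case of the following statement, which makes no assumption on resolutions.

\begin{theorem}\label{thm:general}
Let $f\colon (X,B)\to S$ and $s$ be as in Theorem \ref{thm:main}, with no condition on $\Nres(X,B)$.
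Set $W=\Nklt(X,B)\cup\Nres(X,B)$.
If $\Nklt(X,B)$ meets at least two connected components of $X_s\cap W$, then the conclusions of Theorem \ref{thm:main} hold.
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj} unconditionally in dimension at least five.
The case left open is the one in which a positive-dimensional part of $X_s\cap\Nres(X,B)$ joins the pieces of the non-klt locus.
Log resolutions of $(X,B)$ are used only in Lemma \ref{lem:uniform}.
Recent announcements on resolution in positive characteristic are reported in \cite{JS}; we make no use of them.
\end{remark}

The biregular description gives criteria for connectedness.
The first two below have no counterpart in the birational description.

\begin{corollary}\label{cor}
Let $f\colon(X,B)\to S$ and $s$ be as in the first paragraph of Theorem \ref{thm:main}.
Then $X_s\cap\Nklt(X,B)$ is connected or empty in each of the following cases:
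\begin{enumerate}
\item the $k(s)$-scheme $X_s$ has no non-trivial $\Gm$-action;
\item $\Nklt(X,B)$ is not normal at some point of $X_s$;
\item $-(K_X+B)$ is big over $S$.
\end{enumerate}
\end{corollary}

\subsection*{Structure of the paper}
In \S\ref{sec:prelim} we study differential forms that are traces from every alteration, as in \cite{BST,BMP}.
The main input is Bhatt's vanishing theorem.
In \S\ref{sec:val} we use these forms to define a set $\cN$ of valuations containing the non-klt places.
The definition is modeled on Canton's description of log discrepancies by Frobenius traces \cite{Can}.
In \S\ref{sec:base} we show that the base locus of a big linear series defined by vanishing along $\cN$ cannot join two components of the non-klt locus.
This replaces the minimal model program.
The key step, Proposition \ref{prop:key}, was suggested by the convexity argument of Xu and Zhuang \cite{XZ}, which rests on the summation formula for multiplier ideals.
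In \S\ref{sec:grading} we deduce that two separated non-klt places define opposite filtrations on the section ring of an ample divisor, hence a grading.
The theorems are proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Terminology and conventions}
Schemes are Noetherian and excellent, and they have dualizing complexes.
A \emph{pair} $(X,B)$ consists of a normal integral scheme and an effective $\rr$-divisor with $K_X+B$ $\rr$-Cartier.
We follow \cite{Kol13} for the standard notions, and we omit pull-backs of Cartier divisors from the notation.

When working over a ring $\Lambda$, positivity is relative to $\Lambda$.
In particular, big means big on the generic fiber over the image in $\Spec\Lambda$.
Valuations are real-valued and non-negative on $\Lambda$.
A \emph{semivaluation} may in addition take the value $\infty$ on non-zero elements.
A \emph{divisorial} valuation is one of the form $v=\ord_E$, for a prime divisor $E$ on a normal birational model.
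Its log discrepancy with respect to $(X,B)$ is $A(v)$, and $v$ is a \emph{non-klt place} if $A(v)\le0$.
The locus $\Nklt(X,B)$ is the union of the closed centers of the non-klt places.

\subsection{Paths of valuations}
A \emph{path} on $X$ is a family $(u_\tau)_{\tau\in[0,1]}$ of valuations centered on $X$, with a subdivision of $[0,1]$ into finitely many closed intervals, such that $\tau\mapsto u_\tau(\Gamma)$ is continuous and concave on each interval for every effective Cartier divisor $\Gamma$.
Its \emph{vertices} are the valuations at the ends of the intervals.
For any non-empty set of effective $\qq$-Cartier divisors $\Gamma$, the function $\tau\mapsto\inf_\Gamma u_\tau(\Gamma)$ is concave and upper semicontinuous on each interval.
Hence it is continuous.

\begin{lemma}\label{lem:path}
Let $X$ be normal and integral, and let $Z\subsetneq X$ be closed and connected.
Any two divisorial valuations centered in $Z$ are joined by a path of valuations centered in $Z$, with divisorial vertices.
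\end{lemma}

\begin{proof}
Choose a normal projective birational model $V\to X$ on which the preimage $Z'$ of $Z$ is the support of an effective Cartier divisor, and on which both valuations are components of $Z'$.
The set $Z'$ is connected.
By \cite[XIII.2.1]{SGA2}, its punctured spectrum is connected at each point of codimension at least three in $V$.
So any two components of $Z'$ are joined by a chain of components, with consecutive ones meeting at a point $\zeta$ of codimension two.
On a log resolution of the two-dimensional scheme $\Spec\cO_{V,\zeta}$ \cite{Lip}, the preimage of $Z'$ is a connected simple normal crossing divisor.
The monomial valuations with weights $(1-\tau,\tau)$ at its nodes give the path.
\end{proof}

\begin{lemma}\label{lem:izumi}
Let $(\cO,\mathfrak n)$ be a normal local domain, and let $u,v$ be divisorial valuations over $\Spec\cO$, with $u$ centered at $\mathfrak n$.
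Then $v\le Cu$ on $\cO$ for some $C>0$.
\end{lemma}

\begin{proof}
If $v$ is centered at $\mathfrak n$, this is the theorem of Izumi and Rees \cite[Theorem 1.2]{HS}.
Otherwise, choose a normal projective model on which $v=\ord_E$ and $\mathfrak n$ becomes invertible.
Then $E$ contains a point $\zeta$ of codimension two lying over $\mathfrak n$.
Resolve the local ring at $\zeta$, and let $v'$ be the order of vanishing at a closed point of the strict transform of $E$.
Then $v\le v'$ on $\cO$, and the first case applies to $v'$.
\end{proof}

\subsection{Traces from alterations}
In this subsection $(\Lambda,\fm)$ is a complete local ring.
Let $V$ be a normal integral projective $\Lambda$-scheme of dimension $d$, with function field $\KK$.
Consider the filtered system of normal projective alterations $V'\to V$ with function field inside a fixed algebraic closure $\overline\KK$.
Let $\Div^+(V)$ be the colimit of their groups of Cartier divisors.
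It is a $\qq$-vector space, because we can take roots of local equations.
We say that $g_1,\dots,g_k\in\overline\KK^*$ \emph{generate} $P\in\Div^+(V)$ if $\cO_{V'}(P)=\sum g_j\cO_{V'}$ on some $V'$.
Every non-empty finite subset of $\overline\KK^*$ generates some $P$, and this $P$ is semiample.

For $G\in\Div^+(V)$, set
\[
\HH^i(G)=\varinjlim_{V'}H^i_\fm\bigl(V',\cO(-G)\bigr),\qquad
\cH(G)=\varprojlim_{V'}H^0\bigl(V',\omega_{V'}(G)\bigr).
\]
Here $H^i_\fm$ is cohomology with support in the closed fiber, and the inverse limit is taken along the trace maps.
By duality, $\cH(G)$ is the Matlis dual of $\HH^d(G)$.

We identify $(\eta_{V'})\in\cH(G)$ with the $\KK$-linear map $\phi\colon\overline\KK\to\omega_V\otimes\KK$ given by $\phi(z)=\operatorname{Tr}(z\eta_{V'})$ for $V'$ large.
For $g\in\overline\KK^*$ we put $(g\phi)(z)=\phi(gz)$.
Thus $g\cH(G)=\cH(G-\dv g)$, and $\cH(G)\subset\cH(G')$ if $G\le G'$.

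\begin{theorem}\label{thm:vanishing}
If $G$ is big and semiample, then $\HH^i(G)=0$ for $i<d$.
\end{theorem}

If $\Lambda/\fm$ has positive characteristic, every class is killed by a finite cover.
This is Bhatt's theorem \cite{Bha}, in the form of \cite[Corollary 3.7]{BMP}.
In characteristic zero, the groups vanish on every regular alteration, by \cite[Theorem A]{Mur} and duality.

The first part of the next lemma is the usual Koszul proof of Skoda's theorem \cite[\S9.6]{Laz}.

\begin{lemma}\label{lem:skoda}
\begin{enumerate}
\item Let $g_1,\dots,g_k$ generate $P$, let $Q$ be semiample, and let $Q+P$ be big.
For an integer $N>k$, set $\delta=k/N$.
Then
\[
\cH(Q+P)=\sum_\alpha g^\alpha\,\cH(Q+\delta P),
\]
where $g^\alpha=\prod g_j^{\alpha_j}$ runs over the monomials in the $g_j^{1/N}$ with $\sum\alpha_j=1-\delta$.
\item Let $P$ be big and semiample, and let $N_0,N_1$ be effective with disjoint supports.
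Then $\cH(P+N_0+N_1)=\cH(P+N_0)+\cH(P+N_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $g_j^{1/N}$ generate $P'=P/N$.
Let $G=Q+iP'$ with $i>k$, and consider the exact Koszul complex
\[
0\to\cO(-G)\to\cO(-G+P')^{\oplus k}\to\dots\to\cO(-G+kP')\to0.
\]
By Theorem \ref{thm:vanishing}, in the colimit no term has cohomology below degree $d$.
So $\HH^d(G)\to\HH^d(G-P')^{\oplus k}$ is injective.
Dually, $\cH(G)=\sum_jg_j^{1/N}\cH(G-P')$.
Apply this for $i=N,\dots,k+1$.

(2) Argue in the same way with the exact sequence
\[
0\to\cO(-P-N_0-N_1)\to\cO(-P-N_0)\oplus\cO(-P-N_1)\to\cO(-P)\to0.\qedhere
\]
\end{proof}

The following is a version of the lifting argument of \cite[\S7]{BMP}.

\begin{lemma}\label{lem:generate}
Let $\xi\in V$ be a regular point, not necessarily closed.
Let $x$ be the product of a regular system of parameters $x_1,\dots,x_c$ at $\xi$, and let $\epsilon\in(0,1]$ be rational.
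Then there are a $\qq$-Cartier divisor $G$ on $V$, equal to $\epsilon\dv x$ near $\xi$, and $\phi\in\cH(G)$ such that $x\phi(1)$ generates $\omega_{V,\xi}$.
\end{lemma}

\begin{proof}
Choose effective Cartier divisors $E_i$ on $V$ with equations $x_i$ at $\xi$, and an effective ample Cartier divisor $Q$ missing $\xi$.
We show by induction on $d$ that, for any such choice, $G=kQ+\epsilon\sum E_i$ works for $k\gg0$.
If $d=0$, then $\cH(0)$ consists of all linear functionals, and the claim is clear.

Suppose $c\ge1$.
Let $P$ be the normalization of the component of $E_1$ through $\xi$, and put $G_1=G-\epsilon E_1$.
For $k\gg0$ the divisor $G_1$ is ample, and induction gives $\psi\in\cH(G_1|_P)$ such that $x_2\cdots x_c\psi(1)$ generates $\omega_{P,\xi}$.
An extension of $\ord_P$ to $\overline\KK$ selects a prime divisor on each $V'$, and the normalizations of these divisors are alterations of $P$.
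The sequences $0\to\cO(-G)\to\cO(-G_1)\to\cO_{\epsilon E_1}(-G_1)\to0$ and Theorem \ref{thm:vanishing} give maps
\[
\HH^{d-1}(G_1|_P)\longleftarrow\varinjlim_{V'}H^{d-1}_\fm\bigl(\cO_{\epsilon E_1}(-G_1)\bigr)\lhook\joinrel\longrightarrow\HH^d(G).
\]
Pull $\psi$ back to the middle term and extend it to $\phi\in\cH(G)$.
The above sequences receive a map from the corresponding sequence on $V$ with $\epsilon$ replaced by $1$.
By duality, $\phi(1)$ is a section of $\omega_V(kQ+\sum E_i)$ whose residue along $P$ is $\psi(1)$.
Hence $x\phi(1)$ generates $\omega_{V,\xi}$.

Suppose $c=0<d$.
The previous case, applied to a point of codimension one, gives a $\qq$-Cartier divisor $G'$ and $\phi'\in\cH(G')$ with $\phi'(1)\ne0$.
For $k\gg0$ there is $g\in\KK^*$ with $G'\le kQ+\dv g$, and we take $\phi=g\phi'$.
\end{proof}

\subsection{Multiplier ideals and test ideals}\label{sec:ideals}
Let $X'$ be a smooth projective variety over an algebraically closed field, and let $\Gamma$ be an effective $\qq$-divisor on it.
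We write $J(\Gamma)$ for the multiplier ideal in characteristic zero, and for the test ideal in positive characteristic.
We use three facts.
\begin{itemize}
\item[(J1)] For $u$ divisorial, $u(J(\Gamma))>u(\Gamma)-A_{X'}(u)$, where $A_{X'}$ is the log discrepancy of $X'$.
\item[(J2)] $J(\Gamma)$ is trivial at every point where $\Gamma$ has multiplicity less than $1$.
\item[(J3)] There is a divisor $L_0$, depending only on $X'$, such that $J(\Gamma)\otimes\cO(L+L_0)$ is globally generated whenever $L$ is Cartier and $L\sim_\qq\Gamma$.
\end{itemize}
In characteristic zero, see \cite[9.2.1, 9.5.13 and 9.4.26]{Laz}.
In positive characteristic, see \cite{BST}, \cite{TW} and \cite[Theorem 4.3]{Sch}, respectively.

\subsection{$\pp^1$-links}
\begin{definition}[{cf.\ \cite[\S4.4]{Kol13}}]
A \emph{standard $\pp^1$-link} is a plt pair $(Y,D_0+D_1+\Delta)$ with $\Delta\ge0$ and $\lfloor\Delta\rfloor=0$, together with a projective morphism $q\colon Y\to T$, such that:
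\begin{enumerate}
\item $K_Y+D_0+D_1+\Delta\sim_{\rr}q^*\Xi$ for an $\rr$-Cartier divisor $\Xi$ on $T$;
\item $D_0$ and $D_1$ map isomorphically to $T$; and
\item $(Y_\tau)_{\rm red}\cong\pp^1_{k(\tau)}$ for every $\tau\in T$.
\end{enumerate}
\end{definition}

If $B$ is rational, our divisor $\Xi$ will be rational.
Adding the nef part $-q^*\Xi$ then gives a standard $\pp^1$-link of generalized pairs in the sense of \cite{FW}.

\section{Proof of the main statement}

\begin{setup}\label{setup}
Let $(X,B)$ be a pair, projective over $\Lambda=H^0(X,\cO_X)$.
Let $F$ be the fraction field of $\Lambda$, and $\KK$ the function field of $X$.
Fix a canonical divisor, thereby identifying $\omega_X\otimes\KK$ with $\KK$.
We assume the following.
\begin{itemize}
\item The divisor $\Theta=K_X+B$ is anti-nef.
\item There is a closed subset $W=W_0\sqcup W_1\subsetneq X$, with each $W_i$ closed, outside of which $(X,B)$ is klt and locally has log resolutions.
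\item There are non-klt places $v_0$ and $v_1$ centered in $W_0$ and $W_1$, respectively.
\end{itemize}
Choose an effective very ample divisor $H$ such that the sheaves $I_{W_i}(H)$ are globally generated, and such that $X\setminus H=\Spec\cA$ is regular and misses the supports of $K_X$ and $B$.
Let
\[
R=\bigoplus_{m\ge0}H^0(X,mH)h^m\subset\KK[h].
\]
For $\sigma=gh^m$, put $\dv\sigma=\dv g+mH$.
Let $\cE$ be the set of effective $\qq$-divisors $\Gamma\sim_\qq H$.
\end{setup}

In \S\S\ref{sec:val}--\ref{sec:grading} we also assume that $\Lambda$ is a complete local ring.

\subsection{Valuations compatible with traces}\label{sec:val}
For a valuation $w$ of $\KK$, we write $\overline w$ and $\underline w$ for the maximum and the minimum over the extensions of $w$ to $\overline\KK$.

Let $v=\ord_E$ be divisorial, and let $\phi\in\cH(G)$.
An alteration is finite over the generic point of $E$.
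So the form $\phi(1)$ has a pole of order at most $\lceil\overline v(G)\rceil$ along $E$.
This has two consequences:
\begin{gather}
v(\phi(1))+v(\Theta)+A(v)+\overline v(G)>0,\label{eq:bound}\\
\phi(1)\in H^0(X,K_X+mH)\quad\text{if }G\le mH,\ m\in\zz.\label{eq:regular}
\end{gather}

\begin{definition}
Let $\cN$ be the set of valuations $w$ of $\KK$ such that
\[
w(\phi(1))+w(\Theta)+\overline w(G)\ge0\qquad\text{for all }G\in\Div^+(X)\text{ and }\phi\in\cH(G).
\]
\end{definition}

By \eqref{eq:bound}, every non-klt place belongs to $\cN$.

Let $\cA^+$ be the integral closure of $\cA$ in $\overline\KK$.
By \eqref{eq:regular}, every $\phi\in\cH(\epsilon H)$ maps $\cA^+$ to $\cA$.
A semivaluation $w$ of $\cA$ has a center on $X$, and $w(H)$ and $w(\Theta)$ are finite.
If $z\in\cA^+$ has minimal polynomial $Z^n+\sum_{j\geq 1}a_jZ^{n-j}$ over $\KK$, we put $\underline w(z)=\min_jw(a_j)/j$.
For valuations, this agrees with the previous notation.
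It is continuous in $w$, and it is a lower bound for the value at $z$ of any extension of $w$.

\begin{lemma}\label{lem:criterion}
Let $w$ be a semivaluation of $\cA$, and let $C\in\rr$.
Suppose that
\begin{equation}\label{eq:criterion}
w(\phi(z))+w(\Theta)\ge\underline w(z)-C\epsilon
\end{equation}
for all rational $\epsilon>0$, all $\phi\in\cH(\epsilon H)$ and all $z\in\cA^+$.
Then $w$ is a valuation, and $w\in\cN$.
Conversely, every $w\in\cN$ satisfies \eqref{eq:criterion} with $C=w(H)$.
\end{lemma}

\begin{proof}
The converse follows from $z\phi\in\cH(\epsilon H-\dv z)$.

Suppose that the prime ideal $\xi=\{w=\infty\}$ is non-zero.
Apply Lemma \ref{lem:generate} at $\xi$ with $\epsilon=1/2$ and parameters in $\cA$.
There are $g\in\cA\setminus\xi$ and $k>0$ with $G\le kH+\dv(gx^{1/2})$.
Then $\phi'=gx^{1/2}\phi$ lies in $\cH(kH)$, and $\phi'(x^{1/2})=gx\phi(1)\notin\xi$.
Since $\underline w(x^{1/2})=\infty$, this contradicts \eqref{eq:criterion}.
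So $w$ is a valuation, and \eqref{eq:criterion} holds for all $z\in\overline\KK$ by linearity.

Now let $\phi\in\cH(G)$, with $G$ arbitrary.
On an alteration, choose a very ample $P\ge G$ such that $P-G$ misses the centers of the extensions of $w$.
Let $g_1,\dots,g_r$ generate $P$, so that $\underline w(g_j)\ge-\overline w(G)$.
Choose $g_0\in\KK^*$ and $k>0$ with $P\le kH+\dv g_0$.
By Lemma \ref{lem:skoda}(1), we have $\phi=\sum g^\alpha\phi_\alpha$ with $\phi_\alpha\in\cH(\delta P)$, for arbitrarily small $\delta$.
Apply \eqref{eq:criterion} to $g_0^\delta\phi_\alpha\in\cH(\delta kH)$ and $z=g^\alpha g_0^{-\delta}$.
We obtain
\[
w(\phi(1))+w(\Theta)\ge-(1-\delta)\overline w(G)-\delta w(g_0)-C\delta k,
\]
and we let $\delta$ tend to $0$.
\end{proof}

\begin{lemma}\label{lem:uniform}
For every $\Gamma\in\cE$ there is $C>0$ such that $w(\Gamma)\le Cw(I_W)$ for all $w\in\cN$.
\end{lemma}

\begin{proof}
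We first show that every non-trivial $w\in\cN$ is centered in $W$.
If not, compactifying a chart of a local log resolution gives a normal projective model $V$ that is regular at the center $\xi$ of $w$, and parameters $x_1,\dots,x_c$ at $\xi$ such that
\[
\Theta=K_V+\sum(1-a_i)\dv x_i\quad\text{near }\xi,\qquad a_i>0.
\]
Apply Lemma \ref{lem:generate} with $\epsilon<\min a_i$.
The definition of $\cN$ gives $\sum(\epsilon-a_i)w(x_i)\ge0$.
This is absurd, since $c\ge1$ and $w(x_i)>0$.

The semivaluations $w$ of $\cA$ with $w(\Gamma+H)=1$ form a compact space for pointwise convergence.
Indeed, the condition is closed, and it forces $w(g)\in[-m,\infty]$ for $g\in H^0(X,mH)$.
By Lemma \ref{lem:criterion}, the intersection of this space with $\cN$ is cut out by the closed conditions \eqref{eq:criterion} with $C=1$.
The continuous function $w(I_W)$ is positive on this compact set, so it has a positive lower bound.
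The claim follows by scaling.
\end{proof}

In \S\S\ref{sec:val}--\ref{sec:grading}, the nefness of $-\Theta$ enters only through the next lemma.

\begin{lemma}\label{lem:nef}
Let $D=\dv g+k\Theta+mH$ be effective, with $g\in\KK^*$ and integers $k,m\ge0$.
Let $w$ be a semivaluation of $\cA$, and let $\epsilon>0$ be rational.
Then there is a $\qq$-divisor $\Gamma\ge D$ with $\Gamma\sim_\qq(m+\epsilon)H$ and $w(\Gamma)\le w(D)+\epsilon$.
\end{lemma}

\begin{proof}
Write $\Theta$ as a real combination of effective Cartier divisors supported on $H$.
Increasing the coefficients slightly, we get a $\qq$-Cartier divisor $\Theta'\ge\Theta$ such that $kw(\Theta'-\Theta)\le\epsilon$ and $\epsilon H-k\Theta'$ is ample.
Add to $\dv g+k\Theta'+mH$ an effective divisor that is $\qq$-linearly equivalent to $\epsilon H-k\Theta'$ and misses the center of $w$.
\end{proof}

\subsection{Base loci}\label{sec:base}
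For a set $\cK$ of functions $\cN\to\rr_{\ge0}$ and a valuation $u$ of $\KK$, define
\begin{gather*}
\cE(\cK)=\{\Gamma\in\cE\mid\text{for some }\chi\in\cK,\ w(\Gamma)\ge\chi(w)\text{ for all }w\in\cN\},\\
\theta_u(\cK)=\inf\{u(\Gamma)\mid\Gamma\in\cE(\cK)\}.
\end{gather*}
When $\cK$ is convex, the base conditions of $\cE(\cK)$ can be tested on $\cN$.

\begin{proposition}\label{prop:key}
Let $\cK$ be non-empty and convex.
Let $\Gamma\in\cE$ satisfy $w(\Gamma)\ge\theta_w(\cK)$ for all $w\in\cN$.
Then $u(\Gamma)\ge\theta_u(\lambda\cK)$ for every valuation $u$ and every $\lambda\in(0,1)$.
\end{proposition}

\begin{proof}
{\bf Step 0:} We introduce a compact set of semivaluations.

Let $R^+$ be the $\qq_{\ge0}$-graded ring whose elements of degree $\mu$ are the $\sigma=zh^\mu$ with $z\in\overline\KK$ and $\dv\sigma=\dv z+\mu H\ge0$.
For $0\le\rho\le\mu$, say that $\sigma$ has \emph{level} $\rho$ if there is $\chi\in\cK$ with $\underline w(\dv\sigma)\ge\rho\chi(w)$ for all $w\in\cN$.
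Let $\wt(\sigma)$ be the supremum of the levels of $\sigma$.
Since $\cK$ is convex, levels add under products.
They divide under taking roots.

Let $\Sigma$ be the compact set of semivaluations $\nu$ of $R^+$ such that $\nu\ge\wt$ on homogeneous elements.
It is the Berkovich spectrum of $R^+$ for the seminorm $\|\sigma\|=\inf\max_je^{-\wt(\sigma_j)}$, where the infimum is over the expressions of $\sigma$ as a sum of homogeneous elements $\sigma_j$.
The spectral radius formula \cite[Theorem 1.3.1]{Ber} reads
\begin{equation}\label{eq:spectral}
\min_{\nu\in\Sigma}\nu(\sigma)=-\lim_{N\to\infty}\tfrac1N\log\|\sigma^N\|.
\end{equation}

If $\nu(h)<\infty$, then $w_\nu(z)=\nu(zh^\mu)-\mu\nu(h)$, for $\mu\gg0$, defines a semivaluation of $\cA^+$.
With $c_\nu=\nu(h)-w_\nu(H)$, we have
\begin{equation}\label{eq:shift}
\nu(\sigma)=w_\nu(\dv\sigma)+c_\nu\deg\sigma\qquad\text{for homogeneous }\sigma\in R.
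\end{equation}
Call a non-empty closed subset $\Sigma'\subset\Sigma$ \emph{good} if
\begin{equation}\label{eq:good}
w_\nu(\phi(z))+w_\nu(\Theta)+(\mu+\epsilon)\nu(h)\ge\min_{\nu'\in\Sigma'}\nu'(zh^\mu)
\end{equation}
for all $\nu\in\Sigma'$ with $\nu(h)<\infty$, all $zh^\mu\in R^+$, all $\epsilon>0$ with $\mu+\epsilon\in\zz$, and all $\phi\in\cH(\epsilon H)$.

{\bf Step 1:} We show that $\Sigma$ is good.

Let $\sigma=zh^\mu\neq0$ and $m=\mu+\epsilon$.
Take either $\rho=0$ or $0<\rho<\min_{\nu'\in\Sigma}\nu'(\sigma)$.
By \eqref{eq:spectral}, we can write $\sigma^N=\sum_j\sigma_j^N$ for some $N$, where each $\sigma_j=z_jh^\mu$ is non-zero and has level $\rho$.
Let $P\le\mu H$ be the divisor generated by the $z_j$.
By normality, $z$ is a section of $P$, so $z\phi\in\cH(\epsilon H+P)$.
For arbitrarily small $\delta$, Lemma \ref{lem:skoda}(1) gives
\[
\phi(z)=\sum_\alpha\phi_\alpha(z^\alpha),\qquad
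z^\alpha=\prod_j z_j^{\alpha_j},\qquad\phi_\alpha\in\cH((\epsilon+\delta\mu)H).
\]
The element $\sigma^\alpha=\prod\sigma_j^{\alpha_j}$ has level $(1-\delta)\rho$, and $z^\alpha\phi_\alpha\in\cH(mH-\dv\sigma^\alpha)$.

Fix $\alpha$ with $g=\phi_\alpha(z^\alpha)\ne0$, and set $D=\dv g+\Theta+mH$.
By \eqref{eq:regular}, we have $D\ge B\ge0$.
By the definition of $\cN$, we have $w(D)\ge\underline w(\dv\sigma^\alpha)$ for all $w\in\cN$.
Let $\Gamma'\ge D$ be any $\qq$-divisor with $\Gamma'\sim_\qq(m+\epsilon')H$, where $\epsilon'>0$.
A section in $R$ with divisor $n\Gamma'$ and degree $n(m+\epsilon')$ then has level $n(1-\delta)\rho$.
So \eqref{eq:shift} gives
\[
w_\nu(\Gamma')+(m+\epsilon')c_\nu\ge(1-\delta)\rho.
\]
Choosing $\Gamma'$ by Lemma \ref{lem:nef} and letting $\epsilon'\to0$, we get
\[
w_\nu(g)+w_\nu(\Theta)+m\nu(h)=w_\nu(D)+mc_\nu\ge(1-\delta)\rho.
\]
The same bound holds for the sum $\phi(z)$ in place of $g$.
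Letting $\delta\to0$ and varying $\rho$ gives \eqref{eq:good}.

{\bf Step 2:} We shrink good sets, in the spirit of \cite[Theorem 1.2.1]{Ber}.

Let $\Sigma'$ be good, and let $\sigma\in R$ be homogeneous.
Let $\Sigma''\subset\Sigma'$ be the set where $\nu(\sigma)$ takes its minimum $\gamma$.
We claim that $\Sigma''$ is good.
We may assume $\gamma<\infty$.
For $\nu\in\Sigma''$, apply \eqref{eq:good} to $zh^\mu\sigma^N$.
Since $\phi$ is $\KK$-linear, the left side of \eqref{eq:good} for $zh^\mu$ is at least
\[
\min_{\nu'\in\Sigma'}\bigl(\nu'(zh^\mu)+N(\nu'(\sigma)-\gamma)\bigr).
\]
By compactness, this tends to $\min_{\nu'\in\Sigma''}\nu'(zh^\mu)$ as $N\to\infty$.
The claim follows.

Again by compactness, the intersection of a chain of good sets is good.
So every good set contains a minimal one, say $\Sigma'$.
By the claim, the elements of $\Sigma'$ agree on all homogeneous elements of $R$.
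If they are finite on $h$, they induce a single semivaluation $w$ of $\cA$.
Then $\nu'(zh^\mu)\ge\underline w(z)+\mu\nu(h)$ for $\nu,\nu'\in\Sigma'$.
Thus \eqref{eq:good} gives \eqref{eq:criterion} with $C=\nu(h)$, and $w\in\cN$.

{\bf Step 3:} We conclude.

Suppose that $u(\Gamma)<\theta<\theta_u(\lambda\cK)$ for some real number $\theta$.
Extend $u$ to $\overline\KK$.
Define a valuation of $R^+$ by
\[
\nu_0(\sigma)=\tfrac{1-\lambda}{\theta}\,u(\dv\sigma)+\lambda\deg\sigma
\]
on homogeneous elements, and by the minimum over homogeneous components in general.

We check that $\nu_0\in\Sigma$.
The inequality $\nu_0(\sigma)\geq\wt(\sigma)$ is clear unless $\sigma$ has level $\lambda\deg\sigma$.
In that case, replace $\sigma$ by a power of integral degree $m$.
The $j$-th coefficient $a_j$ of its minimal polynomial over $\KK(h)$ lies in $R$, has degree $jm$, and has level $\lambda jm$.
Thus $u(\dv a_j)\ge\theta jm$ for all $j$ with $a_j\neq0$.
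Hence $u(\dv\sigma)\ge\theta m$, and $\nu_0(\sigma)\ge m\ge\wt(\sigma)$.

Choose $\sigma\in R$ of degree $m>0$ with $\dv\sigma=m\Gamma$.
Then $\nu_0(\sigma)<m$, so $\nu_0(h\sigma^N)<Nm$ for some $N$.
By Steps 1 and 2, the locus in $\Sigma$ where $\nu(h\sigma^N)$ is minimal contains a minimal good set.
Any $\nu$ in the latter satisfies $\nu(h)<\infty$ and $\nu(\sigma)<m$, and it induces some $w\in\cN$.
By \eqref{eq:shift},
\[
w(\Gamma)+c_\nu<1\le w(\Gamma')+c_\nu\qquad\text{for all }\Gamma'\in\cE(\cK).
\]
So $w(\Gamma)<\theta_w(\cK)$, against the hypothesis.
\end{proof}

\begin{proposition}\label{prop:separate}
Let $\Gamma_*\in\cE$, let $\lambda\in(0,1)$ be rational, and put $\chi(w)=\lambda w(\Gamma_*)$.
Then every path from a positive multiple of $v_0$ to a positive multiple of $v_1$ contains a valuation $u$ with $\theta_u(\chi)=0$.
\end{proposition}

\begin{proof}
Put $d_i(w)=w(I_{W_i})$.
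For $t\in[0,1]$, set
\[
\chi_t=\chi+(1-\lambda)\bigl((1-t)d_0+td_1\bigr),
\]
and for an interval $I$ let $\cK_I=\{\chi_t\mid t\in I\}$.

Let $w\in\cN$.
As $W_0\cap W_1=\emptyset$, we have $d_i(w)=0$ for some $i$.
Choose $H_i\in|H|$ containing $W_i$ and missing the center of $w$.
The divisor $\lambda\Gamma_*+(1-\lambda)H_i$ shows that
\begin{equation}\label{eq:ends}
\theta_w(\chi_i)\le\chi(w)\qquad\text{if }d_i(w)=0.
\end{equation}
So Proposition \ref{prop:key} applies to $\cK_{[0,1]}$ and to every $\Gamma\in\cE(\chi)$.

By Lemma \ref{lem:uniform}, there are rational numbers $\lambda'<1<\kappa$ such that $\lambda'\chi_t\ge\kappa\chi$ for $t\in[\frac13,\frac23]$.
Let $\alpha_0(u)$, $\alpha(u)$ and $\alpha_1(u)$ be the numbers $\theta_u(\lambda'\cK_I)$ for $I=[0,\frac13]$, $[\frac13,\frac23]$ and $[\frac23,1]$, respectively.
They are finite, and
\[
\min\{\alpha_0,\alpha,\alpha_1\}\le\theta_u(\chi),\qquad
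\alpha\ge\kappa\,\theta_u(\chi),\qquad
\alpha\le\tfrac12(\alpha_0+\alpha_1).
\]
The first inequality is Proposition \ref{prop:key}.
For the second, note that if $\Gamma\in\cE(\kappa\chi)$ and $H'\in|H|$ misses the center of $u$, then $\kappa^{-1}\Gamma+(1-\kappa^{-1})H'\in\cE(\chi)$.
The third follows by averaging two divisors.
Together, they show that $\alpha_0(u)\ne\alpha_1(u)$ whenever $\theta_u(\chi)>0$.

Mixing the divisor used for \eqref{eq:ends} with such an $H'$, we get $\alpha_1(v_0)\le\lambda'\chi(v_0)$.
Since $v_0\in\cN$ and $d_0(v_0)>0$, we also have $\alpha_0(v_0)>\lambda'\chi(v_0)$.
Thus $\alpha_0-\alpha_1$ is positive at $v_0$, and by symmetry it is negative at $v_1$.
It is continuous along the path, so it vanishes somewhere.
\end{proof}

\begin{corollary}\label{cor:horizontal}
The valuations $v_0$ and $v_1$ are trivial on $F$.
\end{corollary}

\begin{proof}
By symmetry, suppose that $v_0(r)>0$ for some non-zero $r\in\Lambda$.
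Let $Z\subsetneq X$ be the union of the closed fiber and the centers of $v_0$ and $v_1$.
It is connected, so Lemma \ref{lem:path} gives a path from $v_0$ to $v_1$ centered in $Z$.

By Lemma \ref{lem:izumi}, there is $C>0$ such that each vertex $u$ satisfies one of the inequalities
\[
v_0(\Gamma)\le Cu(\Gamma),\qquad v_1(\Gamma)\le Cu(\Gamma),\qquad v_0(\Gamma)+1\le C(u(\Gamma)+1)
\]
for all $\Gamma\in\cE$.
Indeed, if $u$ is centered in the center of $v_i$, we apply the lemma on $X$.
If $u$ is centered in the closed fiber, we apply it at the graded maximal ideal of $R$, to the divisorial valuations $u(\dv\sigma)+\deg\sigma$ and $v_0(\dv\sigma)+\deg\sigma$.

Take $\Gamma_*=H_1+N\dv r$, where $H_1\in|H|$ contains $W_1$ and $N\gg0$, and take $\lambda=\frac12$.
Then $\theta_u(\chi)>0$ at every vertex, and so along the whole path by concavity.
This contradicts Proposition \ref{prop:separate}.
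\end{proof}

\subsection{Opposite filtrations on the generic fiber}\label{sec:grading}
Write $R_F=R\otimes_\Lambda F$.
For $a\in\zz$ and an integer $\ell$, set
\[
R_{F,m,a}=\{\sigma\in R_{F,m}\mid v_0(\dv\sigma)\ge a,\ v_1(\dv\sigma)\ge m\ell-a\}.
\]

\begin{proposition}\label{prop:grading}
There is an integer $\ell>0$ such that
\begin{equation}\label{eq:G}
R_{F,m}=\bigoplus_{a\in\zz}R_{F,m,a}\qquad\text{for all }m\ge0.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 0:} We fix notation.

By Corollary \ref{cor:horizontal}, the $v_i$ are divisorial valuations over the projective variety $X_F$.
So $\ell_i=\sup_{\Gamma\in\cE}v_i(\Gamma)$ is finite and positive.
Let $\Omega$ be the closure of the convex set
\[
\{(a,b)\in\rr^2\mid a\le v_0(\Gamma)\text{ and }b\le v_1(\Gamma)\text{ for some }\Gamma\in\cE\}.
\]
For integers $k,m\ge0$, let $M_{k,m}=H^0(X_F,\lfloor k\Theta\rfloor+mH)\subset\KK$.
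For $g\in M_{k,m}$, set
\[
\tilde v_i(g)=v_i(\dv g+k\Theta+mH)+kA(v_i),\qquad\tilde v=(\tilde v_0,\tilde v_1).
\]
For $g\ne0$ these numbers are integers, because $v_i(\Theta)+A(v_i)\in\zz$.
They are additive under products.
Since $A(v_i)\le0$, Lemma \ref{lem:nef} shows that $\tilde v(g)\in(m+\epsilon)\Omega$ for all rational $\epsilon>0$.
In particular, $\tilde v(g)\in m\Omega$ if $m>0$.

Any two extensions of a divisor from the generic fiber differ by a divisor lying between $-\dv r$ and $\dv r$, for some non-zero $r\in\Lambda$.
So $\cH_F(G)=\cH(G)\otimes_\Lambda F$ depends only on the generic fiber of $G$.
Lemma \ref{lem:skoda}(2) holds for $\cH_F$ as soon as its hypotheses hold on the generic fiber.
Indeed, we can extend $P$ by using a set of generators.
We can make the extensions of the $N_i$ effective and disjoint by blowing up $\cO(-N_0)+\cO(-N_1)$ and subtracting the common part.

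By \cite{dJ}, a component of $(X_{\overline F})_{\rm red}$ has a smooth projective alteration $X'$.
Embed its function field in $\overline\KK$.
Every Cartier divisor on a birational model of $X'$ then comes from an alteration of $X_F$.
Since $H$ is big on $X'$, there are $k_0>0$ and a divisor $G_0\ge0$ on $X'$ such that $k_0H-G_0-L_0$ is very ample, with $L_0$ as in (J3).
Put
\[
\mathcal S_m=\{\phi(1)\mid\phi\in\cH_F(mH-G_0)\}\subset M_{1,m}.
\]
We have $M_{0,j}\mathcal S_m\subset \mathcal S_{m+j}$.
By \eqref{eq:bound}, both $\tilde v_i$ are positive on $\mathcal S_m$.
By Lemma \ref{lem:generate}, there is a non-zero $\eta\in \mathcal S_{m_0}$ for some $m_0>0$.

For each $m>0$, choose a basis of $M_{1,m}$ adapted to the two filtrations defined by $\tilde v_0$ and $\tilde v_1$.

{\bf Step 1:} We show that if a basis vector $e$ occurs in an element of $\mathcal S_m$, then $\tilde v(e)\in m\,\partial\Omega$.

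Write $\tilde v(e)=(ma,mb)$, so that $a,b>0$.
Suppose that $(a,b)$ is interior to $\Omega$.
Choose $\Gamma_*\in\cE$ and a rational $\lambda\in(0,1)$ with $\lambda v_0(\Gamma_*)>a$ and $\lambda v_1(\Gamma_*)>b$.
Let $\chi$ be as in Proposition \ref{prop:separate}.
For an integer $n\gg m$, consider the ideal
\[
\fb=\sum_{\Gamma\in\cE(\chi)}J(n\Gamma)\subset\cO_{X'}.
\]
By (J1), each of the finitely many extensions $u$ of $v_0$ to $X'$ satisfies $u(\fb)>(n+k_0)a$.
Likewise, each extension of $v_1$ satisfies $u(\fb)>(n+k_0)b$.
So all of them are centered in $V(\fb)$.

If a valuation $u$ has its center $\xi$ in $V(\fb)$, then (J2) gives $\theta_u(\chi)\ge u(\fm_\xi)/n>0$.
A path on $X'$ restricts to a path on $X$.
By Lemma \ref{lem:path} and Proposition \ref{prop:separate}, no connected component of $V(\fb)$ contains both the center of an extension of $v_0$ and that of an extension of $v_1$.
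So $\fb=\fb_0\fb_1$, where $\fb_0+\fb_1=\cO_{X'}$ and $\fb_{1-i}$ is trivial at the centers of the extensions of $v_i$.

On the normalized blow-up of $\fb$, let $N_i$ be $\frac m{n+k_0}$ times the divisor of $\fb_i$.
These divisors are disjoint, and they satisfy $\underline v_0(N_0)>ma$ and $\underline v_1(N_1)>mb$.
By (J3), the divisor
\[
P=mH-\tfrac m{n+k_0}G_0-N_0-N_1
\]
is big and semiample.
Therefore Lemma \ref{lem:skoda}(2) gives
\[
\cH_F(mH-G_0)\subset\cH_F(P+N_0+N_1)\subset\cH_F(mH-N_0)+\cH_F(mH-N_1).
\]
By \eqref{eq:bound} and \eqref{eq:regular}, every element of $\mathcal S_m$ is a sum $g_0+g_1$ in $M_{1,m}$ with $\tilde v_0(g_0)>ma$ and $\tilde v_1(g_1)>mb$.
The vector $e$ occurs in neither summand, a contradiction.

{\bf Step 2:} We show that $\ell_0=\ell_1$, and that $\partial\Omega$ meets the open positive quadrant in the segment $a+b=\ell_0$.

For $a<\ell_0$, let $\beta(a)=\max\{b\mid(a,b)\in\Omega\}$.
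This function is concave, non-increasing and non-negative, and $\beta(0)=\ell_1$.
By Step 1, if an element of $\mathcal S_m$ has $\tilde v_0=j<m\ell_0$, then $m\beta(j/m)\in\zz$.

Let $a\in(0,\ell_0)$ be a point where $\beta$ is differentiable.
Choose $g,g'$ in some $M_{0,k}$ with $v_0(g'/g)=1$.
Choose elements $z\in M_{0,n}$ with $n\to\infty$ and $\tilde v_0(z)/n\to a$.
The elements $\eta gz$ and $\eta g'z$ lie in the same $\mathcal S_m$, and they have consecutive values $j$ and $j+1$, with $j/m\to a$.
So $\beta'(a)$ is the limit of the integers $m\beta(\frac{j+1}m)-m\beta(\frac jm)$.
Thus $\beta$ is piecewise linear with integral slopes.
The same holds with the two coordinates exchanged, so the only possible slopes are $0$ and $-1$.

Suppose that $\beta=\ell_1$ on $[0,a_1]$, with $0<a_1<\ell_0$.
Consider the quotients $e/e'$, where $e$ and $e'\neq0$ lie in the same $M_{k,m}$ and have $\tilde v_1\ge m\ell_1$.
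They form a field $\KK'$ with $F\subset\KK'\subset\KK$.
As $\tilde v_1\le m\ell_1$ on non-zero elements, $v_1$ is trivial on $\KK'$.
So $\KK$ is transcendental over $\KK'$.

On the other hand, let $g,g'\in M_{0,k}$ be any non-zero elements, and choose $z\in M_{0,1}$ with $\tilde v_0(z)=0$.
For $N\gg0$, the elements $\eta gz^N$ and $\eta g'z^N$ of $\mathcal S_m$, where $m=m_0+k+N$, have $\tilde v_0<ma_1$.
Let $e$ and $e'$ be the sums of the terms with $\tilde v_0<ma_1$ in their expansions.
By Step 1, we have $e/e'\in\KK'$, and by construction $v_0(eg'/e'g-1)>0$.
Thus $v_0$ has the same value group and residue field on $\KK'$ as on $\KK$.
Since $v_0$ is divisorial, Abhyankar's inequality shows that $\KK$ is algebraic over $\KK'$.
This is a contradiction.

Hence $\beta(a)=\ell_1-a$ on $[0,\ell_0)$, and $\ell_1\ge\ell_0$.
By symmetry, $\ell_0=\ell_1$.
Call this number $\ell$.

{\bf Step 3:} We construct the grading.

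Let $Q_{k,m,a}=\{g\in M_{k,m}\mid\tilde v_0(g)\ge a,\ \tilde v_1(g)\ge m\ell-a\}$.
By Step 2, both inequalities are equalities for $g\ne0$.
So the sum of these spaces over $a\in\zz$ is direct, and we get a $\zz^3$-graded domain
\[
Q=\bigoplus_{k,m,a}Q_{k,m,a}\,y^kh^m\subset\KK[y,h].
\]
Put $\hat\eta=\eta yh^{m_0}$.
By Steps 1 and 2, we have $\hat\eta R_F\subset Q$.

Let $\widehat Q$ be the localization of $Q$ at its non-zero homogeneous elements.
It is a Laurent polynomial ring over a field, so it is Noetherian and normal.
Let $\sigma\in R_{F,m}$ be non-zero.
Since $\hat\eta\sigma^N\in Q$ for all $N$, we have $\sigma\in\widehat Q$.

Let $\sigma_0$ and $\hat\eta_0$ be the components of $\sigma$ and $\hat\eta$ with the least index $a$.
Then $\hat\eta_0\sigma_0^N$ is the lowest component of $\hat\eta\sigma^N$.
So it lies in the finite $R_F$-module $\bigoplus_jM_{1,j}yh^j$ for every $N$.
As $R_F$ is normal, it follows that $\sigma_0\in R_F$.
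Being a quotient of two homogeneous elements of $Q$, the element $\sigma_0$ lies in some $Q_{0,m,a}h^m$.
Induction on the number of components of $\sigma$ gives \eqref{eq:G}.
Finally, $\ell$ is an integer because $R_{F,1}\ne0$.
\end{proof}

\subsection{Main proof}\label{sec:proof}
From now on, $\Lambda$ need not be complete or local.

\begin{proposition}\label{prop:action}
In Setup \ref{setup}, suppose that $v_0$ and $v_1$ are trivial on $F$ and that \eqref{eq:G} holds.
Then:
\begin{enumerate}
\item $\KK=\KK_0(t)$ for a field $\KK_0\supset F$, and $v_0,v_1$ are the points $0,\infty$ of $\pp^1_{\KK_0}$.
\item For a suitable choice of $K_X$, the divisor $\Theta$ is zero on $\pp^1_{\KK_0}$.
Moreover, if $w$ is a multiple of a divisorial valuation, then $w(\Theta)$ depends only on $w|_{\KK_0}$.
\item $A(v_0)=A(v_1)=0$, and there is no other non-klt place.
\item The grading \eqref{eq:G} restricts to a grading $R=\bigoplus R_{m,a}$.
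The resulting $\Gm$-action on $X$ preserves the components of $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since the sum \eqref{eq:G} is direct, the non-zero elements of $R_{F,m,a}$ have values exactly $a$ and $m\ell-a$.
Inverting all of them, we obtain a ring $\KK_0[t^{\pm1},\sigma^{\pm1}]$, where $\KK_0$ is a field, $\sigma$ has degree $m=1$, and $t$ has degree $m=0$.
The $v_i$ are trivial on $\KK_0$.
As $v_0(\KK^*)=\zz$, we can choose $t$ with $v_0(t)=-v_1(t)=1$.
This proves (1).

It also shows that $\Spec\KK_0[t^{\pm1}]$ is a localization of $X$.
So $B$ restricts to an effective divisor $B^\circ$ on it, and on $\pp^1_{\KK_0}$ we have
\[
0\ge\deg\Theta=-A(v_0)-A(v_1)+\deg B^\circ.
\]
Hence $A(v_0)=A(v_1)=0$ and $B^\circ=0$.
Take for $K_X$ the divisor of the product of $dt/t$ with a canonical form of $\KK_0$.
Then $\Theta$ is zero on $\pp^1_{\KK_0}$.

Let $w$ be a divisorial valuation of $\KK$ that is non-trivial on $\KK_0$.
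Its restriction is a multiple of a divisorial valuation $u$.
Let $P=\pp^1_{\cO_u}$, with closed fiber $P_u$.
Let $P'\to P$ be a sequence of point blow-ups such that $P'$ maps to $X$.
On $P'$, the divisor $\Theta$ is anti-nef and supported in the closed fiber.
By Zariski's lemma, it is a multiple of that fiber.
This proves (2).

It follows that the crepant boundary on $P$ is $\{0\}+\{\infty\}+(1-\gamma)P_u$ for some $\gamma\in\rr$, and that
\[
A(w)=A_0(w)+\gamma\,w(P_u).
\]
Here $A_0$ is the log discrepancy of $(P,\{0\}+\{\infty\}+P_u)$.
It is a non-negative integer.
It vanishes exactly when $w$ is \emph{monomial}, that is, when $w(\sum c_jt^j)=\min_j w(c_jt^j)$ for all $c_j\in\KK_0$.

On $P'$, the sections $0$ and $\infty$ are joined by a chain of fiber components with $A_0=0$.
If $\gamma\le0$, the image of this chain lies in $\Nklt(X,B)\subset W$ and connects $W_0$ to $W_1$.
This is impossible, so $\gamma>0$.
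This proves (3).
It also shows that $w$ is monomial whenever $A(w)\le1$.

In particular, every prime divisor of $X$ that does not dominate $\Spec\Lambda$ is monomial.
These divisors cut out $R$ inside $R_F$.
So the components of an element of $R$ with respect to \eqref{eq:G} lie in $R$.
Finally, each component of $B$ is monomial or equal to some $v_i$, so its ideal in $R$ is bigraded.
This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
{\bf Step 0:} We reduce to Setup \ref{setup}.

The set $W$ is closed, since $\Nklt(X,B)$ is closed outside $\Nres(X,B)$.
Split $X_s\cap W$ into two disjoint closed sets, both meeting $\Nklt(X,B)$.
As $W$ is proper over $S$, the splitting lifts over the henselization at $s$.
So it lifts to a splitting $W=W_0\sqcup W_1$ over an affine \'etale neighborhood with the same residue field.
After shrinking this neighborhood, $X$ is connected, hence integral.
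Choose non-klt places $v_i$ whose centers lie in $W_i$ and meet $X_s$.
We are now in Setup \ref{setup}, and $\Lambda$ has a unique prime $\fm$ over $s$.

{\bf Step 1:} We prove (1) and (2).

Let $\widehat\Lambda$ be the completion of $\Lambda_\fm$.
The map $\Lambda\to\widehat\Lambda$ is regular, so the base change preserves normality, log resolutions and log discrepancies.
Write $v_i=\ord_{E_i}$ on a normal model of $X$.
The base change $\widehat E_i$ is reduced and non-empty, and its components are non-klt places.
Choosing one component for each $i$ puts us in Setup \ref{setup} over $\widehat\Lambda$.

By Corollary \ref{cor:horizontal} and Propositions \ref{prop:grading} and \ref{prop:action}, there are only two non-klt places over $\widehat\Lambda$, and they dominate the base.
So each $\widehat E_i$ is irreducible, and $v_i$ is trivial on $F$.
Therefore the spaces $R_{F,m,a}$ commute with the base change, and \eqref{eq:G} descends to $F$.

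Thus Proposition \ref{prop:action} applies to $X$.
It gives the action, which is faithful because $t$ has weight one.
Its source and sink are the centers
\[
Z_0=\Proj\bigoplus_mR_{m,0},\qquad Z_1=\Proj\bigoplus_mR_{m,m\ell}
\]
of $v_0$ and $v_1$.
Each of these two rings is the degree zero part of the normal ring $R$ for some $\zz$-grading, so it is normal.
Its part with $m=0$ is $\Lambda$.
Hence $Z_i$ is normal and $H^0(Z_i,\cO_{Z_i})=\Lambda$.
In particular, $Z_i\cap X_s$ is connected.

{\bf Step 2:} We construct $q\colon Y\to T$ as a compactified Seifert bundle, cf.\ \cite[\S9.3]{Kol13}.

Choose finitely many bihomogeneous generators of the $\Lambda$-algebra $R$ with $m>0$.
Choose a rational $\lambda\in(0,\ell)$ different from their slopes $a/m$, and set $T=\Proj\bigoplus_mR_{m,\lambda m}$.
It is normal and projective over $\Lambda$, with function field $\KK_0$.

Let $U\subset X$ be the locus where some element of slope $\lambda$ does not vanish.
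By the choice of $\lambda$, it is covered by the open sets $\{\sigma_-\sigma_+\ne0\}$, where $\sigma_-$ and $\sigma_+$ are generators of slope less than and greater than $\lambda$.
Such an open set is the spectrum of a normal $\zz$-graded ring $C=\bigoplus C_j$, and it is the preimage in $U$ of the open subset $\Spec C_0\subset T$.
The ring $C$ has a homogeneous unit $y$ of degree $e>0$, and we can take the same $e$ on all charts.

Let $Y$ be obtained by gluing the schemes $\Spec C_{\ge0}$ and $\Spec C_{\le0}$.
It is normal, and it is finite over the $\pp^1$-bundle over $T$ with local coordinates $y$.
So $Y$ is projective over $T$.
The complement of $U$ in $Y$ consists of the two sections $D_0=V(C_{>0})$ and $D_1=V(C_{<0})$, and $\ord_{D_i}=v_i$.

Let $\tau\in T$, and localize $C$ at $\tau$.
For $g\in C_j$, the element $g^ey^{-j}$ lies in $\cO_{T,\tau}$.
So either $g$ is a unit of $C$, or $g^e\in\fm_\tau y^j$.
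Let $g_1$ be a homogeneous unit of least positive degree.
Then the reduced fibers of $C_{\ge0}$ and $C_{\le0}$ are $k(\tau)[g_1]$ and $k(\tau)[g_1^{-1}]$.
Hence $(Y_\tau)_{\rm red}\cong\pp^1_{k(\tau)}$.

{\bf Step 3:} We prove (3).

Let $\Delta$ be the closure of $B|_U$ in $Y$, and choose $K_X$ as in Proposition \ref{prop:action}(2).
Then $\Theta|_U$ is a real combination of Cartier divisors with no component dominating $T$.
Let $D$ be one of them.
Its norm to $\Spec C_0[y^{\pm1}]$ is the pull-back of a Weil divisor on $T$, which is Cartier by flat descent.
Since the fibers of $q$ are irreducible, the pull-back of this norm to $U$ is $eD$.
So $\Theta|_U=(q^*\Xi)|_U$ for an $\rr$-Cartier divisor $\Xi$ on $T$.
As $K_Y$ has coefficient $-1$ along each $D_i$, we get
\[
K_Y+D_0+D_1+\Delta=q^*\Xi.
\]

It remains to check that $w(\Theta)=w(q^*\Xi)$ for every divisorial valuation $w$.
If $w$ is trivial on $\KK_0$, both sides vanish.
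Otherwise, both depend only on $w|_{\KK_0}$, by Proposition \ref{prop:action}(2).
Choose a chart $\Spec C_0$ containing the center of $w|_{\KK_0}$, and replace $w$ by the monomial extension with $w(y)=0$.
This valuation is centered in $U$, where the two divisors agree.

So $(Y,D_0+D_1+\Delta)$ is crepant birational to $(X,B)$.
Its only non-klt places are $D_0$ and $D_1$.
Hence it is plt and $\lfloor\Delta\rfloor=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $X_s\cap\Nklt(X,B)$ is stable under specialization, and it is obtained from $X_s\cap W$ by removing finitely many closed points.
These points are therefore isolated in $X_s\cap W$.
So $\Nklt(X,B)$ meets at least two connected components of $X_s\cap W$, and Theorem \ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $X_s\cap\Nklt(X,B)$ is disconnected, and apply Theorem \ref{thm:main}.
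The linearized sheaf $\cO_X(H)$ has different weights along $Z_0$ and $Z_1$.
Since $X_s$ is connected, the action on $X_s$ is non-trivial, which excludes (1).
Normality is \'etale local, so Theorem \ref{thm:main}(1) excludes (2).
Finally, $K_X+B$ has degree zero on the closure of the generic orbit, which excludes (3).
\end{proof}

\begin{thebibliography}{BMP+23}

\bibitem[Ber90]{Ber} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Bha20]{Bha} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+23]{BMP} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{138} (2023), 69--227.

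\bibitem[Bir20]{Bir} C.~Birkar, \emph{On connectedness of non-klt loci of singularities of pairs}, arXiv:2010.08226.

\bibitem[BST15]{BST} M.~Blickle, K.~Schwede, and K.~Tucker, \emph{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015), 61--109.

\bibitem[Can17]{Can} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[CJS20]{CJS} V.~Cossart, U.~Jannsen, and S.~Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[CP19]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem[Das26]{Das} S.~Das, \emph{Connectedness principle in the complex analytic setting}, arXiv:2611.34654.

\bibitem[dJ96]{dJ} A.~J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

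\bibitem[FS23]{FS} S.~Filipazzi and R.~Svaldi, \emph{On the connectedness principle and dual complexes for generalized pairs}, Forum Math. Sigma \textbf{11} (2023), Paper No. e33.

\bibitem[FW20]{FW} S.~Filipazzi and J.~Waldron, \emph{Connectedness principle for $3$-folds in characteristic $p>5$}, arXiv:2010.08414.

\bibitem[HH19]{HH} C.~D. Hacon and J.~Han, \emph{On a connectedness principle of Shokurov--Koll\'ar type}, Sci. China Math. \textbf{62} (2019), 411--416.

\bibitem[HS01]{HS} R.~H\"ubl and I.~Swanson, \emph{Discrete valuations centered on local domains}, J. Pure Appl. Algebra \textbf{161} (2001), 145--166.

\bibitem[JS26]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Kol92]{Kol92} J.~Koll\'ar (ed.), \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211, 1992.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, Cambridge Univ. Press, 2013.

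\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Lip78]{Lip} J.~Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. \textbf{107} (1978), 151--207.

\bibitem[Mor24]{Mor} J.~Moraga, \emph{Birational complexity and conic fibrations}, arXiv:2403.17251.

\bibitem[Mur21]{Mur} T.~Murayama, \emph{Relative vanishing theorems for $\mathbf{Q}$-schemes}, arXiv:2101.10397.

\bibitem[NT20]{NT} Y.~Nakamura and H.~Tanaka, \emph{A Witt Nadel vanishing theorem for threefolds}, Compos. Math. \textbf{156} (2020), 435--475.

\bibitem[Sch14]{Sch} K.~Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. \textbf{696} (2014), 69--87.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

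\bibitem[Sho92]{Sho} V.~V. Shokurov, \emph{Three-dimensional log perestroikas}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{56} (1992), 105--203.

\bibitem[Tem08]{Tem} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem[TW04]{TW} S.~Takagi and K.-i. Watanabe, \emph{On F-pure thresholds}, J. Algebra \textbf{282} (2004), 278--297.

\bibitem[XZ21]{XZ} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\end{thebibliography}
\end{document}
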